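# Deterministic Truthful Auctions via a Spare Bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study deterministic truthful mechanisms for combinatorial auctions with $m$ items, $b$ copies of each item, and arbitrary monotone valuations. Efficient algorithms approximate the optimal welfare within $O(m^{1/(b+1)})$, and this exponent is the best possible. The best known deterministic truthful mechanisms achieve $O(m/\log m)$ for $b=1$ and $O(b\,m^{1/(b-2)})$ for $b\ge3$, the latter bound dating from 2003.

We show that a few extra units close this gap. For every $b\ge1$ we give a deterministic truthful $O(b\,m^{1/(b+1)})$-approximation that makes polynomially many queries and needs one extra copy of only $O(m^{1/(b+1)})$ items. With no extra units, this gives ratio $O(b\,m^{1/b})$ for every $b\ge2$, and in particular $O(\sqrt m)$ for two copies. The mechanism resembles the pre-sale bundling of Feldman and Lucier: one copy of every item is packed into an indivisible lot, which is offered alongside linearly priced items.

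## 1 Introduction

An auctioneer who wants to allocate goods efficiently faces two obstacles. The buyers' preferences are too large to be communicated in full, and the buyers may misstate them. Approximation algorithms overcome the first obstacle, and the VCG mechanism overcomes the second. A basic question of algorithmic mechanism design is how much welfare is lost when both must be overcome at once.

The standard model has $m$ indivisible items, each available in $b$ copies, and $n$ agents. Each agent wants at most one copy of each item and has an arbitrary monotone valuation over sets of items. The seller may ask polynomially many value and demand queries. Without incentives, the optimal welfare can be approximated within $O(m^{1/(b+1)})$, and efficient algorithms cannot improve the exponent [3, 15]. Randomized truthful mechanisms match this exponent [5, 12, 13].

Deterministic mechanisms are far behind. For $b=1$ the best known ratio is $O(m/\log m)$ [17], and whether $O(\sqrt m)$ is possible is a central open problem [6, 16]. For larger supply, Bartal, Gonen and Nisan [3] achieve $O(b\,m^{1/(b-2)})$. Their bound is sublinear in $m$ only when $b\ge4$. As far as we know, no $O(m^{1-\epsilon})$ guarantee has been published for two or three copies.

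In a different context, Feldman and Lucier [8] showed how much a seller gains by deciding what counts as an item. Their seller first packs goods into indivisible bundles and then sets linear prices, so that every agent receives a demanded set. Their $O(\sqrt m)$-approximations combine a sale of small sets with the option of merging goods into one large bundle for a single buyer. These algorithms produce equilibria, but they are not designed for truthfulness: an agent's report influences the bundles and prices that he faces.

Our truthful mechanism has a similar form. Each agent faces a market of linearly priced items and one pre-packed *lot*, which contains a copy of every item. His prices are determined by the other agents' reports, and he receives what he demands. The work lies in coordinating these personal markets so that the resulting demands are both valuable and nearly compatible.

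### 1.1 Our Results and Techniques

| Supply | Previous deterministic truthful | This paper, exact supply | This paper, $O(m^{1/(b+1)})$ extra units | Optimal exponent without incentives |
|---|---|---|---|---|
| $b=1$ | $O(m/\log m)$ | – | $O(m^{1/2})$ | $1/2$ |
| $b=2$ | no $O(m^{1-\epsilon})$ | $O(m^{1/2})$ | $O(m^{1/3})$ | $1/3$ |
| $b=3$ | no $O(m^{1-\epsilon})$ | $O(m^{1/3})$ | $O(m^{1/4})$ | $1/4$ |
| $b\ge4$ | $O(b\,m^{1/(b-2)})$ | $O(b\,m^{1/b})$ | $O(b\,m^{1/(b+1)})$ | $1/(b+1)$ |

*Table 1: Approximation ratios for monotone valuations with polynomially many queries. The last column refers to algorithms that respect the supply exactly.*

**A few extra units.** Our main result, Theorem 4.1, is a deterministic truthful mechanism that attains the exponent $1/(b+1)$ for every $b\ge1$. It exceeds the supply by one unit on $O(m^{1/(b+1)})$ items, whose identity depends on the reports. For the classical case $b=1$, it is an $O(\sqrt m)$-approximation that sells $O(\sqrt m)$ items twice and all others at most once.

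**Exact supply.** When $b\ge2$, the seller can hold back one copy to cover the excess. This gives a feasible mechanism with ratio $O(b\,m^{1/b})$ (Theorem 5.1), which improves the exponent of [3] for every $b\ge3$ and extends to $b=2$.

We do not obtain the exponent $1/(b+1)$ under exact supply. In particular, we do not resolve the case $b=1$ without extra units.

**Techniques.** There are two difficulties. First, each agent's prices must be scaled using the other agents' values, so different agents work with different estimates. We divide the agents into zones, each with its own price scale, and open each zone for a range of estimates. The ranges overlap enough that, in a valuable market, one zone is open for all of its members. They are narrow enough that at most two zones are open for anyone.

Second, the agent who values the lot most may pass it over in favor of a few cheap items. This alone can cost a factor of $\Omega(m)$ (Appendix A). Our remedy depends on where this agent lies. If he is in a late zone, his position shows that much value precedes him, and this opens the item market for the others. If he is in the first zone, the lot passes to the runner-up. We arrange that the runner-up has no competing offer in this event.

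### 1.2 Relation to Prior Work

Pre-sale bundling with linear prices was introduced by Feldman, Gravin and Lucier [7], and its market-clearing form by Feldman and Lucier [8]. Comparing an allocation of small sets with the grand bundle is an older device. It appears in truthful mechanisms for single-minded agents [14] and in randomized mechanisms [5].

The closest work is that of Bartal, Gonen and Nisan [3]. We take from it the use of multiplicatively increasing item prices, which goes back to online routing [2], and the use of spare supply for the highest bidder. The zones, the admission rule and the transfer of the lot are our additions. Fotakis, Krysta and Ventre [9] obtain the ratio $O(b\,m^{1/b})$ in a different model, without money, in which the seller can detect overbidding.

For $b=1$, the known deterministic mechanisms optimize exactly over a restricted range of allocations [11, 17], and $\Theta(m/\log m)$ is optimal for this method [17]. The lower bound of Dobzinski, Ron and Vondrák [6] concerns a stronger notion of truthfulness, in which honest behavior must be dominant at every step of the communication protocol. We use the standard notion, as do [3, 17].

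Making agents agree on an estimate computed from the others' bids is the idea behind consensus auctions [10], which rely on randomization. Aggarwal et al. [1] exploit the order of the agents to derandomize digital-goods auctions.

## 2 Preliminaries

Let $M$ be the set of $m$ items and $N=\{1,\dots,n\}$ the set of agents, with $n\ge2$. Agent $i$ has a monotone valuation $v_i:2^M\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$, and his utility is his value minus his payment. We write $g_i=v_i(M)$.

An allocation gives a set $x_i\subseteq M$ to each agent, and its welfare is $\sum_i v_i(x_i)$. The *load* of an item is the number of sets that contain it. The allocation is *$b$-feasible* if all loads are at most $b$. Throughout,
$$r=\max\{2,\lceil m^{1/(b+1)}\rceil\},\qquad\text{so that}\qquad r^{b+1}\ge m .$$

A value query returns $v_i(S)$. A demand query at item prices $p$ returns a set maximizing $v_i(S)-p(S)$, with ties broken by a fixed rule. "Polynomial" means polynomial in $n$, $m$, $b$ and the bit length of the values.

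A mechanism is *truthful* if, for all reports of the others, each agent maximizes his utility by reporting his true valuation. When such a mechanism is run through queries, answering honestly is an ex-post Nash equilibrium.

### 2.1 Menus and the Configuration LP

A *menu* is a list of sets with nonnegative prices that includes $\emptyset$ at price $0$. The following principle is standard.

**Claim 2.1.** *Suppose each agent's menu depends only on the others' reports, and he receives an entry that maximizes his reported utility. Then the mechanism is truthful and individually rational.*

*Proof.* Every report yields an entry of the same menu. The true report yields a best entry, which is at least as good as $\emptyset$. ∎

For $T\subseteq N$, let $f(T)$ be the value of the configuration LP
$$\max\sum_{i\in T}\sum_S v_i(S)\,y_{i,S}\quad\text{s.t.}\quad \sum_S y_{i,S}\le1\ \ (i\in T),\qquad \sum_{i\in T}\sum_{S\ni e}y_{i,S}\le b\ \ (e\in M),\qquad y\ge0 .$$
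Every $b$-feasible allocation has welfare at most $f(N)$. The value $f(T)$ can be computed exactly with polynomially many queries, since demand queries give a separation oracle for the dual [4].

**Claim 2.2.**

*(a) The function $f$ is monotone, $f(T\cup T')\le f(T)+f(T')$, and $f(\{i\})\le g_i$.*

*(b) For all prices $p\ge0$, we have $f(T)\le b\,p(M)+\sum_{i\in T}\max_S\,(v_i(S)-p(S))$.*

*Proof.* A feasible solution stays feasible when it is restricted to fewer agents or extended by zeros, and a single agent has total weight at most $1$. This gives (a). For (b), write $v_i(S)=(v_i(S)-p(S))+p(S)$ in the objective. Apply the agent constraints to the first term and the item constraints to the second. ∎

## 3 Selling Individual Items

We first describe how item prices are set. The procedure takes a set of agents $T$ and a scale $V>0$, and measures value in units of $U=brV$. The *depth* of an agent $i\in T$ is
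$$d(i)=f(\{k\in T:k<i\})/U .$$
For each integer $z\ge1$, we define *zone* $z$ and its *target* by
$$Z_z=\{i\in T:\ 16^z\le d(i)<2\cdot16^z\},\qquad X_z=16^zV/8 .$$
We also set $Z_0=\emptyset$. Depth is nondecreasing in $i$, so the zones are intervals of $T$ that appear in increasing order. Some agents belong to no zone.

Within a zone, agents reserve demanded sets one at a time until the target is met. Each reservation of an item multiplies its price by $r$. A zone respects the reservations of the preceding zone and ignores older ones. Reservations are tentative, and Section 4 decides which of them become sales.

> **Algorithm 1: Market$(T,V)$**
>
> Set $R_i=\emptyset$ for all $i\in T$. For each nonempty zone $Z_z$, in increasing order of $z$:
>
> 1. Set $w=0$. For each item $e$, let $\ell_e$ be the number of $k\in Z_{z-1}$ with $e\in R_k$.
> 2. For each $i\in Z_z$ in increasing order, as long as $w<X_z$:
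>    - *Quote* to $i$ the prices $p^i_e=X_z\,r^{\ell_e+1}/m$.
>    - Let $R_i$ be the demand of $i$ at $p^i$.
>    - Add $v_i(R_i)$ to $w$, and add $1$ to $\ell_e$ for every $e\in R_i$.

The zone of $i$, whether he is quoted, and the prices $p^i$ depend only on $V$ and on the agents of $T$ who precede him.

**Theorem 3.1.** *Suppose that $g_i<2V$ for all $i\in T$. Then the following hold for every $z\ge1$.*

*(a) The sets $R_i$ with $i\in Z_{z-1}\cup Z_z$ are $b$-feasible, and at most $5r$ items have load exactly $b$.*

*(b) If $f(T)\ge2\cdot16^zU$, then $\sum_{i\in Z_z}v_i(R_i)\ge X_z$.*

Both parts use the potential $\Phi(\ell)=\frac1m\sum_e r^{\ell_e}$.

**Lemma 3.2.** *Under the hypothesis of Theorem 3.1, $\Phi(\ell)\le5$ throughout Algorithm 1.*

*Proof.* Since $X_z\ge2V$, the total value reserved in zone $z$ is less than $X_z+2V\le2X_z$. A demanded set has nonnegative utility, so the reservation of agent $i$ raises the potential by
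$$\frac{r-1}{m}\sum_{e\in R_i}r^{\ell_e}\ \le\ \frac{p^i(R_i)}{X_z}\ \le\ \frac{v_i(R_i)}{X_z}.$$
Hence each zone raises $\Phi$ by at most $2$.

Now add the same sets to the zero vector, whose potential is $1$. The increments are no larger than before, because they are monotone in the loads. The resulting vector therefore has potential at most $3$, and it is the vector with which the next zone starts. Thus every zone starts with $\Phi\le3$ and ends with $\Phi\le5$. ∎

*Proof of Theorem 3.1.* (a) An item with $\ell_e=b$ costs $X_zr^{b+1}/m\ge2V$, so no agent of $T$ demands it. By induction over the zones, all loads are at most $b$. An item of load $b$ contributes $r^b/m\ge1/r$ to the potential, so there are at most $5r$ such items.

(b) Let $P$ be the prefix of $T$ consisting of the agents of depth less than $16^z$. It is nonempty, since the first agent has depth $0$. Applying Claim 2.2(a) to the last agent of $P$, and using $2V\le U$, gives $f(P)<(16^z+1)U$.

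The set $P\cup Z_z$ is either all of $T$ or the set of predecessors of an agent of depth at least $2\cdot16^z$. In both cases $f(P\cup Z_z)\ge2\cdot16^zU$. By subadditivity,
$$f(Z_z)>(16^z-1)U\ge\tfrac{15}{16}\cdot16^zU .$$

Suppose that the zone ends with $w<X_z$. Then all of its members were quoted. Let $p_e=X_zr^{\ell_e+1}/m$ be the prices given by the final loads. Prices only rise within a zone, so each member $i$ has utility at most $v_i(R_i)$ at $p$. Moreover, $p(M)=rX_z\Phi(\ell)\le5rX_z$. Claim 2.2(b) now gives
$$f(Z_z)\le5brX_z+w\le6brX_z=\tfrac34\cdot16^zU ,$$
a contradiction. ∎

## 4 Selling the Bundle

The item market guarantees welfare only when $f(T)$ is large compared with $brV$. In the remaining case it suffices to sell the lot $M$ to one agent of high value. We now combine the two sales.

The *level* of agent $i$ is $\lambda_i=2^{\lfloor\log_2g_i\rfloor}$, with $\lambda_i=0$ if $g_i=0$. The *leader* of a set of agents is its member of highest level, with ties broken toward the largest index.

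Algorithm 2 builds the menu of agent $i$ in three steps. Step 1 offers the lot at the smallest value with which $i$ would become the overall leader. Step 2 decides whether $i$ may buy at item prices. Step 3 discounts the lot when the leader would turn it down.

> **Algorithm 2: Menu$(i)$**
>
> Let $a$ be the leader of $N\setminus\{i\}$, let $V=\lambda_a$, and let $U=brV$. If $V=0$, offer the lot at price $0$ and stop.
>
> 1. **The lot.** Offer the lot at price $V$ if $i>a$, and at price $2V$ if $i<a$.
> 2. **Items.** Run Market$(N\setminus\{a\},V)$ up to the turn of $i$. Let
> $$\rho_i=f(N\setminus\{a,i\})/U,\qquad \sigma_i=f(\{k:k<a,\ k\ne i\})/U .$$
> Agent $i$ is *admitted in zone $z$* if he is quoted in zone $z$ and both of the following hold:
>    - (A1) $3\cdot16^z\le\rho_i\le4\cdot16^{z+1}$;
>    - (A2) $\sigma_i\ge48$ or $\rho_i\ge1280$.
>
>    If he is admitted, also offer every set $S$ at price $p^i(S)$.
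> 3. **The discount.** If $i>a$, imagine that $\lambda_i=V/2$. Suppose that $i$ would then be the leader of $N\setminus\{a\}$, and that $a$, facing Steps 1 and 2 of his own menu, would be admitted in zone $1$ and would not choose the lot. In this case, lower the price of the lot for $i$ to $V/2$.

Agent $i$ *chooses the lot* if $g_i>0$ and the lot is a utility-maximizing entry of his menu. Otherwise he receives his demand at $p^i$ if he is admitted, and $\emptyset$ if he is not. He pays the price of the entry he receives. We call this mechanism **SpareBundle**.

**Theorem 4.1.** *For every $b\ge1$, SpareBundle is deterministic, truthful and individually rational, and makes polynomially many queries. Its welfare is at least $f(N)/(2564\,br)$. Every item has load at most $b+1$, and at most $5r$ items have load $b+1$. The allocation becomes $b$-feasible when the set given to the leader of $N$ is removed.*

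We treat incentives first, then feasibility, and then welfare.

### 4.1 Truthfulness and Queries

**Lemma 4.2.** *SpareBundle is truthful and individually rational, and makes polynomially many queries.*

*Proof.* Steps 1 and 2 of Menu$(i)$ do not use $v_i$, because the quote to $i$ depends only on his predecessors.

These two steps use the leader only through his index and level. Indeed, he is excluded from the market and from the sets that define $\rho_i$ and $\sigma_i$. Step 3 evaluates the two steps for agent $a$, with $i$ as leader and with an imagined level for $i$. It is therefore well defined and does not use $v_i$ either. Each agent receives a utility-maximizing entry, so Claim 2.1 applies.

A menu requires at most two evaluations of Steps 1 and 2. Each takes $O(n)$ values of $f$ and $O(n)$ further queries. ∎

### 4.2 Feasibility

If at most one agent has $g_i>0$, then that agent, if he exists, receives the lot for free, and all others receive nothing. The theorem holds in this case, so we assume that at least two agents have $g_i>0$.

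Let $t$ be the leader of $N$, and let $s$ be the leader of $N\setminus\{t\}$. From now on we write
$$V=\lambda_t,\quad V'=\lambda_s,\quad U=brV,\quad U'=brV',$$
$$\rho=f(N\setminus\{t\})/U,\qquad \sigma=f(\{k:k<t\})/U .$$
The menu of $t$ is built from Market$(N\setminus\{s\},V')$. All other menus are built from one common run, Market$(N\setminus\{t\},V)$. Theorem 3.1 applies to this run, since $g_i<2V$ for all $i$. Claim 2.2(a) and $2V\le U$ also give
$$\rho-1\le\rho_i\le\rho\qquad\text{and}\qquad\sigma-1\le\sigma_i\le\sigma\qquad\text{for all } i\ne t. \tag{1}$$

**Claim 4.3.** *Agent $t$ can afford the lot at his Step 1 price, and no other agent can.*

*Proof.* If $t>s$, the price for $t$ is $V'\le g_t$. If $t<s$, the tie-breaking rule forces $V\ge2V'$, so the price is $2V'\le g_t$.

An agent $i<t$ faces the price $2V>g_i$. An agent $i>t$ has $\lambda_i\le V/2$, so he faces the price $V>g_i$. ∎

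We say that a *handover* occurs if $t<s$, $V=2V'$, and $t$ is admitted in zone $1$ and does not choose the lot.

**Lemma 4.4.** *If a handover occurs, then no agent other than $t$ is admitted, and $s$ is the only agent who chooses the lot. Otherwise, no agent other than $t$ chooses the lot.*

*Proof.* Suppose that some $i\ne t$ chooses the lot. By Claim 4.3 he received the discount, so $i>t$ and $V/2\le g_i<V$. The level imagined in Step 3 is thus his actual level, and $i=s$. Since $t<s$, agent $t$ receives no discount, and his actual menu is the one simulated in Step 3. Hence a handover occurs.

Conversely, suppose that a handover occurs, so that $U'=U/2$. Agent $t$ lies in zone $1$ of his own market, and $s$ does not precede him. Therefore $f(\{k:k<t\})<32U'$, that is, $\sigma<16$. Condition (A1) for $t$ gives $f(N\setminus\{s,t\})\le1024U'$, and so $\rho\le513$.

By (1), condition (A2) fails for every $i\ne t$. The conditions of Step 3 hold for $s$, so his menu consists of $\emptyset$ and the lot at price $V/2\le g_s$. He chooses the lot. ∎

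**Lemma 4.5.** *The sets given to $N\setminus\{t\}$ are $b$-feasible. In the full allocation, all loads are at most $b+1$, and at most $5r$ items have load $b+1$.*

*Proof.* Suppose first that a handover occurs. Then only $s$ and $t$ receive items, so the claim is immediate for $b\ge2$. For $b=1$, the items of load $2$ are those bought by $t$. The target of his zone is $2V'=V$, so each of them costs him at least $Vr/m\ge V/r$. Since $g_t<2V$, he buys fewer than $2r$ items.

Otherwise, every agent $i\ne t$ receives his reservation $R_i$ from the common run if he is admitted, and nothing if he is not. Suppose that two such agents are admitted in zones $z\le z'$. By (A1) and (1),
$$3\cdot16^{z'}\le\rho\le4\cdot16^{z+1}+1,$$
and so $z'\le z+1$. By Theorem 3.1(a), the sets given to $N\setminus\{t\}$ are $b$-feasible and exhaust at most $5r$ items. The set given to $t$ adds at most $1$ to each load. ∎

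### 4.3 Welfare

**Lemma 4.6.** *The welfare of SpareBundle is at least $f(N)/(2564\,br)$.*

*Proof.* By Claim 2.2(a), $f(N)\le(\rho+1)U$. We distinguish two cases.

*Case 1: $\sigma\ge49$ or $\rho\ge1281$.* Since $\rho\ge\sigma$, we have $\rho\ge49$. The intervals $[3\cdot16^z+1,\ 4\cdot16^{z+1}]$ with $z\ge1$ cover $[49,\infty)$. Choose $z$ whose interval contains $\rho$.

By (1), every agent quoted in zone $z$ of the common run satisfies (A1) and (A2), and is therefore admitted. Each of them receives value at least $v_i(R_i)$. By Theorem 3.1(b), the welfare is at least $X_z=16^zV/8$. On the other hand,
$$f(N)\le(64\cdot16^z+1)\,brV\le520\,br\,X_z .$$

*Case 2: $\sigma<49$ and $\rho<1281$.* Now $f(N)\le1282\,brV$, so it suffices to find an agent who receives value at least $V/2$.

If $t$ chooses the lot, he receives value at least $V$. If $V\ge4V'$, the lot costs him at most $2V'\le V/2$. His utility, and hence his value, is then at least $V/2$ whichever entry he receives.

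It remains to consider the case where $V\le2V'$ and $t$ does not choose the lot. He can afford it by Claim 4.3, so he must be admitted in some zone $z$ of his own market. If $z\ge2$, then
$$f(\{k:k<t\})\ge f(\{k:k<t,\ k\ne s\})\ge256U'\ge128U,$$
contradicting $\sigma<49$. Thus $z=1$.

Condition (A1) now gives $\rho_t\le1024$, so (A2) can hold only through $\sigma_t\ge48$. Together with the definition of zone $1$, this yields
$$f(\{k:k<s,\ k\ne t\})\ge48U'>32U'>f(\{k:k<t,\ k\ne s\}).$$
If $s<t$, the first set would be contained in the last, contradicting monotonicity. So $t<s$, and the tie-breaking rule gives $V=2V'$. A handover therefore occurs. By Lemma 4.4, agent $s$ receives the lot, which is worth at least $V/2$ to him. ∎

Lemmas 4.2, 4.5 and 4.6 together prove Theorem 4.1.

## 5 Exact Supply

SpareBundle never needs more than one extra copy of an item. When $b\ge2$, this copy can be taken from the seller's own stock.

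**Theorem 5.1.** *For every $b\ge2$, there is a deterministic, truthful and individually rational mechanism that makes polynomially many queries, always returns a $b$-feasible allocation, and approximates the optimal $b$-feasible welfare within $O(b\,m^{1/b})$.*

*Proof.* Run SpareBundle with supply $b-1$, so that its parameter is $r'=\max\{2,\lceil m^{1/b}\rceil\}$. By Theorem 4.1, all loads are at most $b$.

Let $\mathrm{OPT}$ be the optimal $b$-feasible welfare. Scaling an optimal allocation by $(b-1)/b$ gives a solution of the configuration LP with supply $b-1$. The welfare is therefore at least
$$\frac{b-1}{b}\cdot\frac{\mathrm{OPT}}{2564\,(b-1)\,r'}=\frac{\mathrm{OPT}}{2564\,b\,r'} .\qquad∎$$

If valuations are given as explicit lists of XOR bids, all queries can be answered in polynomial time. Theorems 4.1 and 5.1 then give polynomial-time mechanisms.

A single coin toss also removes the extra units, and it preserves the exponent $1/(b+1)$.

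**Corollary 5.2.** *For every $b\ge1$, there is a $b$-feasible, truthful-in-expectation $O(b\,m^{1/(b+1)})$-approximation that makes polynomially many queries and uses one random bit.*

*Proof.* Run SpareBundle and toss a fair coin. On heads, serve and charge only the leader of $N$. On tails, serve and charge only the others. Both outcomes are $b$-feasible by Theorem 4.1. Whatever an agent reports, he receives his entry with probability exactly $1/2$. All utilities and the welfare are therefore halved in expectation. ∎

## A Necessity of Coordinating the Two Sales

One might hope that, given a spare copy, the lot and the items could simply be sold side by side. Suppose that each agent $i$ may take the lot at price $G_i=\max_{k\ne i}g_k$, or any unsold items at price $G_i/\sqrt m$ each. The following example shows that this loses a linear factor even when all agents report honestly.

**Example.** Let $m>4$. Two agents value $M$ at $1$ and every other nonempty set at $2/\sqrt m$. Each of $m$ further agents wants a different single item, for a value of $1/(2\sqrt m)$. Serving these $m$ agents yields welfare $\sqrt m/2$.

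Here $G_i=1$ for every $i$, so the $m$ small agents buy nothing. Each of the two large agents has utility $0$ from the lot and $1/\sqrt m$ from a single item, so both buy single items. The lot goes unsold and the welfare is $4/\sqrt m$, a loss of a factor of at least $m/8$.
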